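\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\ok}{\overline{k}}
\newcommand{\oK}{\overline{K}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
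\newtheorem{example}[theorem]{Example}

\title{Transcendental Brauer--Manin obstruction\\ for arbitrary finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth compactification of $SL_n/H$ over a number field $K$, with $H$ a finite constant group. Which transcendental Brauer classes of $X$ obstruct weak approximation? Such obstructions were known for some specially constructed groups. We prove, for every $H$, that all transcendental classes of $p$-power order obstruct as soon as $K$ has a $p$-adic place of degree at least $2d-2$, where $d$ is the number of generators of a Sylow $p$-subgroup. (The inequality is taken strict at dyadic places without $\sqrt{-1}$.) The bound $2d-2$ cannot be lowered over any $K$ containing $\mu_p$. In particular, over a field containing the $|H|$-th roots of unity, every group with non-zero Bogomolov multiplier gives a negative answer to the Grunwald problem. For odd $p$ we also find the least order of a $p$-group with a purely transcendental obstruction: it is $p^5$, or $3^6$ when $p=3$ and $\mu_9\not\subset K$.
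\end{abstract}

\section{Introduction}

Let $K$ be a number field, $H\subset SL_n(K)$ a finite group, and $X$ a smooth compactification of $U=SL_{n,K}/H$. Weak approximation on $X$ amounts to a positive answer to the Grunwald problem for $H$, that is, to the density of $H^1(K,H)$ in $\prod_vH^1(K_v,H)$ \cite[Sec.\ 1.2]{Har07}. The Brauer--Manin obstruction to it has an algebraic part, which explains Wang's counterexample, and a transcendental part. The latter comes from $\Br X/\Br_1X$, a subgroup of the {\bf Bogomolov multiplier} $B_0(H)=\Br \overline X$.

Many groups with $B_0(H)\neq0$ are known, but a transcendental class need not give an obstruction. The first quotients $SL_n/H$ where one does were found by Demarche, Lucchini Arteche and Neftin \cite[Cor.\ 5.2, Ex.\ 5.3]{DLN}. Demeio \cite[Thm.\ 1.5]{Dem} showed that, if $p\geq5$ and $\mu_p\subset K$, there is a metabelian group $H$ of exponent $p$ such that
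\begin{equation}\label{Eq:pure}
\Br_aX=0\qquad\text{and}\qquad X(\A_K)^{\Br X}\neq X(\A_K),
\end{equation}
where $\Br_aX=\Br_1X/\Br K$. His groups come from a counting argument and have order at least $p^{6p+3}$. Further metabelian examples are due to Lagarde \cite[Thm.\ 1.5]{Lag}. In each case the group is built for the purpose. We consider the following question instead.

\begin{question}
Given $H$ and $K$, which transcendental classes obstruct weak approximation?
\end{question}

Call a finite extension $k/\Q_p$ {\bf $d$-large} if $[k:\Q_p]\geq 2d-2$, with strict inequality in the case where $p=2$ and $\sqrt{-1}\notin k$. Our main result is that one such completion makes all the $p$-primary transcendental classes obstruct, and independently of each other.

\begin{theorem}\label{Thm:main}
Let $K$ be a number field, $p$ a prime, and $H$ a finite group whose Sylow $p$-subgroups can be generated by $d$ elements. Let $v\mid p$ be a place with $K_v$ $d$-large. Then for every character $\theta:\Br X/\Br_1X\to\Q/\Z$ of $p$-power order there is a point $P\in U(\A_K)$, equal to the base point away from $v$, such that
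\[
(P,\beta)_{BM}=\theta(\beta)\qquad\text{for all }\beta\in\Br X.
\]
In particular, every transcendental class of $p$-power order has non-constant Brauer--Manin pairing on $X(\A_K)^{\Br_1X}$.
\end{theorem}

There is no solvability assumption on $H$. Transcendental classes of $p$-power order exist only if $\mu_p\subset K$, and then $[K_v:\Q_p]\geq p-1$. So for $d\leq(p+1)/2$ no assumption on $K$ is needed. The assumption also disappears when $K$ has enough roots of unity.

\begin{corollary}\label{Cor:B0}
Let $H$ be any finite group, and assume that $\mu_{|H|}\subset K$. Then $\Br_aX=0$, $\Br X/\Br K=B_0(H)$, and the Brauer--Manin map
\[
X(\A_K)\longrightarrow\Hom(B_0(H),\Q/\Z)
\]
is surjective. Thus \eqref{Eq:pure} holds if and only if $B_0(H)\neq0$.
\end{corollary}

The set $X(K)$ is dense in $X(\A_K)^{\Br X}$ for supersolvable $H$ by Harpaz and Wittenberg \cite[Thm.\ B]{HW}, and for solvable $H$ by a recent preprint of Demeio \cite[Thm.\ 1.1]{DemSolv}. For these groups, and $\mu_{|H|}\subset K$, \emph{the Grunwald problem therefore has a positive answer if and only if $B_0(H)=0$}. The corollary also has a version for all homogeneous spaces.

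\begin{corollary}\label{Cor:hom}
Let $Y$ be a smooth compactification of a homogeneous space of a connected linear algebraic group over $K$. There is a finite extension $K_0/K$ such that, for every finite $L/K_0$, we have $\Br Y_L/\Br_1Y_L=\Br\overline Y$, and every character of this group is the pairing with a point of $Y(\A_L)$. In particular, if $\Br\overline Y\neq0$, weak approximation fails over every such $L$.
\end{corollary}

The bound in Theorem \ref{Thm:main} is optimal.

\begin{theorem}\label{Thm:sharp}
Let $d\geq2$ and $\mu_p\subset K$. Assume that every place $v\mid p$ satisfies one of the following:
\begin{itemize}
\item[(a)] $[K_v:\Q_p]<2d-2$;
\item[(b)] $p=2$, $d$ is even, $[K_v:\Q_2]=2d-2$, $\sqrt2\in K_v$ and $\sqrt{-1}\notin K_v$.
\end{itemize}
Then there are a $p$-group $H$ with $d$ generators and a transcendental class in $\Br X$, of order $p$, that vanishes on $X(K_v)$ for all places $v$ of $K$.
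\end{theorem}

So if $\mu_p\subset K$ with $p$ odd, or if $p=2$ and $\sqrt{-1}\in K$, a $p$-adic place of degree at least $2d-2$ is \emph{necessary and sufficient} for all $p$-primary transcendental classes of all groups as in Theorem \ref{Thm:main} to obstruct. Case (b), for instance $K=\Q(\sqrt2)$ and $d=2$, shows that the strict inequality cannot be dropped. The two theorems leave open only the other cases where $p=2$, $\sqrt{-1}\notin K_v$ and $[K_v:\Q_2]$ is exactly $2d-2$.

We then return to Demeio's theorem and give it its optimal form for all odd primes.

\begin{theorem}\label{Thm:orders}
Let $p$ be odd and $\mu_p\subset K$. The least order of a $p$-group satisfying \eqref{Eq:pure} is $3^6$ if $p=3$ and $\mu_9\not\subset K$, and is $p^5$ in all other cases. For $p\geq5$ it is attained by a metabelian group of exponent $p$ that does not depend on $K$.
\end{theorem}

Demeio's examples served to answer a question of Harari on ramified descent. For a torsor $\lambda:V\to U_0$ under a finite commutative group $M$ over a dense open $U_0\subseteq X$, let $X(\A_K)^\lambda$ be the closure in $X(\A_K)$ of the images of the adelic points of all twists of $V$. The question \cite[Question 1.2]{Dem} is whether this set is cut out by a certain subgroup of $\Br_1X$. With a non-constant stabilizer we get a negative answer over every number field, with $M$ of rank two.

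\begin{proposition}\label{Prop:anyK}
For every number field $K$ and every odd prime $p$, there is a finite $K$-group $H$ of order $p^6$, constant if $\mu_p\subset K$, that satisfies \eqref{Eq:pure}. Moreover, $X(\A_K)^\lambda\neq X(\A_K)$ for some geometrically connected torsor $\lambda$ under $\Z/p\Z\times\mu_p$.
\end{proposition}

\paragraph{Structure of the paper}
Section \ref{Sec:Notation} fixes the notation, and Section \ref{Sec:Brauer} collects standard facts on $\Br X$. In Section \ref{Sec:Local} we prove Theorem \ref{Thm:main} and its corollaries. The idea is to write an arbitrary element of the Schur multiplier as a value of the Demushkin relation of $K_v$, in a way that the algebraic classes do not detect. Theorem \ref{Thm:sharp} is proved in Section \ref{Sec:Sharp}, and Theorem \ref{Thm:orders} and Proposition \ref{Prop:anyK} in Section \ref{Sec:Small}. Appendix \ref{App:word} contains the group-theoretic lemma used in Section \ref{Sec:Local}, and Appendix \ref{App:other} discusses related work.

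\section{Notation}\label{Sec:Notation}

\paragraph{Fields}
The letter $k$ stands for a field of characteristic $0$, with absolute Galois group $\Gamma_k$ and group of roots of unity $\mu(k)$. For a place $v$ of the number field $K$ we write $\Gamma_v=\Gamma_{K_v}$. If $v$ is finite, of norm $Nv$, the tame quotient of $\Gamma_v$ is generated by a Frobenius $\sigma$ and an inertia element $\tau$, with the relation $\sigma\tau\sigma^{-1}=\tau^{Nv}$.

\paragraph{Groups}
We put $x^y=y^{-1}xy$ and $[x,y]=x^{-1}y^{-1}xy$. Longer commutators are left-normed, and $H'=[H,H]$. For profinite groups, subgroups are closed and maps are continuous. We write $H_2(H)=H_2(H,\Z)$ and $\widehat H=\Hom(H,\ok^*)$. The group $B_0(H)\subseteq H^2(H,\ok^*)$ consists of the central extensions in which commuting elements of $H$ have commuting lifts.

\paragraph{Quotients}
For a finite subgroup $H\subset SL_{n,k}$ we keep the notation $U\subseteq X$, and $e\in U(k)$ is the image of the identity. The group $H$ is constant, except in Section \ref{SSec:p6}. The embedding is arbitrary. For each field $k'\supseteq k$, taking the fibre of $SL_n\to U$ gives a surjection $U(k')\to H^1(k',H)$.

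\paragraph{Brauer group}
The kernel of $\Br X\to\Br\overline X$ is $\Br_1X$. Its elements are called algebraic, and all other classes transcendental. The subscript in $\Br_eU$ and $\Br_eX$ indicates the classes vanishing at $e$, so that $\Br X=\Br k\oplus\Br_eX$. The Brauer--Manin pairing is $(P,\beta)_{BM}=\sum_v\inv_v\beta(P_v)$. We use \emph{Harari's criterion} \cite[Thm.\ 2.1.1]{Har94}: over $K$, a Brauer class on a dense open $U_0\subseteq X$ belongs to $\Br X$ if and only if it vanishes on $U_0(K_v)$ for almost all $v$.

\section{Unramified Brauer groups of $SL_n/H$}\label{Sec:Brauer}

The material of this section is essentially known; see \cite{CT14,LA19}. We have $k[SL_n]^*=k^*$, $\Pic SL_n=0$ and $\Br SL_{n,k}=\Br k$. The Hochschild--Serre spectral sequence of $SL_{n,k}\to U$ therefore gives
\[
\Br_eU=H^2(H,k^*),
\]
compatibly with field extensions and with restriction to subgroups. Over $\ok$ this identifies $\Br\overline X$ with $B_0(H)$ \cite{Bog}. The value of $\beta$ at a point with fibre $\varphi:\Gamma_{k'}\to H$ is the pullback of $\beta$ to $H^2(\Gamma_{k'},\overline{k'}^*)$. We denote it by $\beta(\varphi)$. If $\beta$ comes from a central extension $E$ of $H$ by $\mu_m\subset k^*$, then $\beta(\varphi)=0$ if and only if $\varphi$ lifts to $E$.

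Kummer theory gives $\Ext(H^{ab},k^*)=H^1(k,\widehat H)$, so the universal coefficient sequence reads
\begin{equation}\label{Eq:UCT}
0\to H^1(k,\widehat H)\to\Br_eU\xrightarrow{\ \beta\mapsto\bar\beta\ }\Hom(H_2(H),\mu(k))\to0.
\end{equation}
The left term consists of the algebraic classes. For such a class $\alpha$, the value $\alpha(\varphi)$ is the cup product $\alpha\cup\varphi^{ab}$ up to sign, where $\varphi^{ab}$ is the projection of $\varphi$ to $H^{ab}$.

To describe $\bar\beta$, write $H=F/R$ with $F$ free, so that $H_2(H)=(R\cap F')/[F,R]$. Let $\beta$ come from a central extension $E$ of $H$ by $C\subseteq k^*$. Then $\bar\beta$ is the restriction to $R\cap F'$ of any lift $F\to E$. Its image is $C\cap E'$.

If $H$ is a $p$-group, the universal coefficient theorem for $\mu_{p^\infty}(k)$ lets us write each $\beta\in\Br_eU$ as
\begin{equation}\label{Eq:split}
\beta=\beta_0+\alpha,\qquad \beta_0\in H^2(H,\mu_{p^\infty}(k)),\quad\alpha\in H^1(k,\widehat H).
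\end{equation}
The two summands may be ramified even when $\beta$ is not.

\begin{lemma}\label{Lem:alg}
\begin{itemize}
\item[(i)] If $H$ is generated by elements $h$ with $\mu_{\ord h}\subset k$, then $\Br_aX=0$.
\item[(ii)] If $H$ is a $p$-group and $\beta\in\Br_eX$, the class $\alpha$ in \eqref{Eq:split} vanishes over $k(\mu_{p^\infty})$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\mu_{\ord h}\subset k$, then $SL_n/\langle h\rangle$ is stably rational, so every class in $\Br_eX$ restricts to zero on $\langle h\rangle$. If such elements generate $H$, then $\widehat H$ embeds in the product of the constant modules $\widehat{\langle h\rangle}$. Hence an element of $H^1(k,\widehat H)=\Hom(\Gamma_k,\widehat H)$ that vanishes on all these $\langle h\rangle$ is zero. This proves (i).

For (ii) we may assume $\mu_{p^\infty}\subset k$. Both $\beta$ and $\beta_0$ vanish on all cyclic subgroups, the latter because $\mu_{p^\infty}$ is divisible. So does $\alpha$, and thus $\alpha=0$.
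\end{proof}

\begin{lemma}\label{Lem:unram}
Let $E$ be a central extension of $H$ by $\mu_m$ whose class lies in $B_0(H)$. If $\mu_{\exp E}\subset K$, then $E$ defines an element of $\Br_eX$.
\end{lemma}

\begin{proof}
Let $v$ be a finite place prime to $|E|$, and let $\varphi:\Gamma_v\to H$. Then $\varphi$ is tame and $Nv\equiv1\bmod\exp E$. So $\varphi(\sigma)$ and $\varphi(\tau)$ commute. Their lifts to $E$ commute as well, and hence satisfy the tame relation. Thus $\varphi$ lifts to $E$, and Harari's criterion applies.
\end{proof}

\begin{proposition}\label{Prop:B0}
If $\mu_{|H|}\subset K$, the map $\Br_eX\to B_0(H)$ is an isomorphism.
\end{proposition}

\begin{proof}
It is injective by Lemma \ref{Lem:alg}(i). An element of $B_0(H)$ vanishes on every cyclic subgroup, so it is killed by the index of that subgroup. It is therefore killed by $m=|H|/\exp H$, and comes from an extension by $\mu_m$. The exponent of this extension divides $|H|$, and we conclude by Lemma \ref{Lem:unram}.
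\end{proof}

\section{The Brauer--Manin pairing at a $p$-adic place}\label{Sec:Local}

\subsection{The Demushkin relation}

Let $k/\Q_p$ be an extension of finite degree $\delta$ containing $\mu_p$. Let $q=|\mu_{p^\infty}(k)|$, and let $\cG$ be the maximal pro-$p$ quotient of $\Gamma_k$. By the theorems of Demushkin, Serre and Labute \cite[Thms.\ 7--9]{Lab}, $\cG$ has a minimal presentation with $\delta+2$ generators and the single relator
\begin{equation}\label{Eq:Dem}
r=x_0^2\prod_{i=1}^{\ell}a_i^{m_i}[a_i,b_i],\qquad \ell=\lfloor\delta/2\rfloor+1 .
\end{equation}
Here the generator $x_0$ is present only when $\delta$ is odd, which forces $q=2$, and
\[
(m_1,\dots,m_\ell)=
\begin{cases}
(q,0,\dots,0)&\text{if }q\neq2,\\
(4,0,\dots,0)&\text{if }q=2\text{ and }\delta\text{ is odd},\\
(2+2^f,0,\dots,0)\text{ or }(2,2^f,0,\dots,0),\ f\geq2,&\text{if }q=2\text{ and }\delta\text{ is even}.
\end{cases}
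\]

The cyclotomic character $\chi:\cG\to\Z_p^*$ satisfies
\begin{equation}\label{Eq:chi}
\chi(x_0)=-1,\qquad\chi(a_i)=1\text{ for all }i,\qquad\chi(b_i)=1\text{ if }m_i=0.
\end{equation}
We recall why (cf.\ \cite[Thm.\ 4]{Lab}). The map $H^1(\cG,\Z_p(1))\to H^1(\cG,\mu_p)$ is onto by Kummer theory. By Nakayama's lemma, a cocycle in $\Z_p(1)$ may then take arbitrary values on the generators. Take the cocycle supported on $x_0$, on $b_i$, or on $a_i$. Its vanishing on $r$ gives the three identities, in this order.

Given a central extension of $\cG$ by $\mu_q$, we may lift the generators and evaluate $r$. The result does not depend on the lifts, since all exponent sums in $r$ are divisible by $q$. This defines an injective homomorphism $H^2(\cG,\mu_q)\to\mu_q$. On the other hand, $H^2(\cG,\mu_q)=H^2(k,\mu_q)\cong\frac1q\Z/\Z$ \cite[Sec.\ VII.5]{NSW}. So there is an isomorphism $\iota:\mu_q\to\frac1q\Z/\Z$ such that the local invariant of an extension is $\iota$ of the value of $r$.

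\subsection{Realizing the Schur multiplier}

\begin{theorem}\label{Thm:local}
Assume that $k$ is as above and is $d$-large. Let $H\subset SL_n(k)$ be a finite group whose Sylow $p$-subgroups can be generated by $d$ elements. For every $c\in H_2(H)$ of $p$-power order there is a homomorphism $\varphi:\Gamma_k\to H$ such that
\[
\inv\beta(\varphi)=\iota(\bar\beta(c))\qquad\text{for all }\beta\in\Br_eX.
\]
\end{theorem}

\begin{proof}
The element $c$ comes from $H_2$ of a Sylow $p$-subgroup, and restriction to a subgroup preserves unramified classes. So we may assume that $H$ is a $p$-group.

\emph{Construction of $\varphi$.} Put $j=1$ if $q=2$ and $\delta$ is even, and $j=0$ otherwise. Since $k$ is $d$-large, we have $j+d\leq\ell$. The integer $m=m_{j+1}$ is divisible by $p$, and by $4$ if $p=2$. Moreover $m_i=0$ for $i>j+1$.

Write $H=F/R$, with $F$ free on $g_1,\dots,g_d$. The central subgroup $R/[F,R]$ of $F/[F,R]$ is finitely generated, with torsion subgroup $H_2(H)$. Dividing by a complement of $H_2(H)$ in it, we get a finite $p$-group with derived subgroup $F'/[F,R]$. By Lemma \ref{Lem:word}, applied to this group, there are $u_1\in F'$ and $u_2,\dots,u_d\in F$ such that
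\[
w=u_1^m[u_1,g_1][u_2,g_2]\cdots[u_d,g_d]
\]
lies in $R\cap F'$ and represents $c$. Substitute $u_i$ for $a_{j+i}$ and $g_i$ for $b_{j+i}$, for $1\leq i\leq d$, and $1$ for all other generators of $\cG$. This turns $r$ into $w$, and so defines a homomorphism $\varphi:\cG\to H$. Note that $\varphi^{ab}$ kills $x_0$ and every $a_i$ with $m_i\neq0$.

Let $\beta\in\Br_eX$, and write $\beta=\beta_0+\alpha$ as in \eqref{Eq:split}.

\emph{The value of $\beta_0$.} Let $E$ be the extension of $H$ by $\mu_q$ with class $\beta_0$. A lift $F\to E$ provides lifts of the images of the generators of $\cG$. The value of $r$ on them is the image of $w$, which is $\bar\beta(c)$. Hence $\inv\beta_0(\varphi)=\iota(\bar\beta(c))$.

\emph{The value of $\alpha$.} Let $\cG_1$ be the quotient of $\cG$ by the normal closure of $x_0^2$ and of the $a_i$ with $m_i\neq0$. By \eqref{Eq:Dem}, it is the free pro-$p$ product of the following groups:
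\begin{itemize}
\item $\langle x_0\rangle\cong\Z/2\Z$, if $x_0$ is present;
\item $\langle b_i\rangle\cong\Z_p$, for each $i$ with $m_i\neq0$;
\item the group $\Sigma$ generated by the remaining $a_i,b_i$, with relator $\prod[a_i,b_i]$.
\end{itemize}
Both $\varphi^{ab}$ and, by \eqref{Eq:chi}, $\chi$ factor through $\cG_1$. By Lemma \ref{Lem:alg}(ii), $\alpha$ is inflated from $\chi(\cG)$. So $\alpha\cup\varphi^{ab}$ is inflated from a cup product in $H^2(\cG_1,\mu_{|H|})$. This class vanishes on $\langle x_0\rangle$ because $\varphi^{ab}$ does. It vanishes on $\langle b_i\rangle$ because that group is free. It vanishes on $\Sigma$ because $\chi$, and hence $\alpha$, is trivial there. An extension of a free pro-$p$ product by a finite $p$-group splits if it splits over each factor. Thus $\alpha(\varphi)=0$, which proves the theorem.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:main} and its corollaries}

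\begin{proof}[Proof of Theorem \ref{Thm:main}]
By \eqref{Eq:UCT}, $\Br X/\Br_1X$ is a subgroup of $\Hom(H_2(H),\mu(K_v))$. If $\mu_p\not\subset K_v$ then $\theta=0$, and we take $P=e$. Otherwise, extend $\theta$ to a character of $p$-power order of the larger group. Every such character is of the form $f\mapsto\iota(f(c))$, with $c\in H_2(H)$ of $p$-power order. Take for $P_v$ a point whose fibre is the homomorphism $\varphi$ of Theorem \ref{Thm:local}, and take $e$ at the other places. The required identity holds on $\Br_eX$ by that theorem, and on $\Br K$ by reciprocity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:B0}]
The statements on the Brauer group are Proposition \ref{Prop:B0}. Let $p^a>1$ be the order of a Sylow $p$-subgroup, $d\leq a$ its minimal number of generators, and $v\mid p$. Then
\[
[K_v:\Q_p]\geq p^{a-1}(p-1)\geq2^{a-1}\geq2a-2\geq 2d-2.
\]
If $p=2$, then either $\sqrt{-1}\in K$, or $a=1$ and the inequality is strict. So $K_v$ is $d$-large. Now apply Theorem \ref{Thm:main} to each primary component of a character of $B_0(H)$, using one place above each prime dividing $|H|$.
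\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:hom}]
Over $\oK$ write the homogeneous space as $G/J$. After replacing $G$ by a cover, we may assume that its quotient by its radical $N$ is simply connected. By \cite[Thm.\ 1.1]{CGR}, there is a finite subgroup $H\subseteq J$ such that $H^1(k,H)\to H^1(k,J)$ is onto for every field $k\supseteq\oK$. Applied to the generic fibre of $G\to G/J$, this gives a rational section of $G/H\to G/J$. Embed $H$ in $SL_n$, put $W=(G\times SL_n)/H$, and consider the projections
\[
G/J\xleftarrow{\ f\ }W\xrightarrow{\ g\ }U=SL_n/H.
\]
The map $g$ is a $G$-torsor. The map $f$ has a rational section, because $W\to G/H$ is an $SL_n$-torsor. The group $\Br\overline Y$ is finite, since $\overline Y$ is unirational. Choose $K_0\supset\mu_{|H|}$ over which all these data and all elements of $\Br\overline Y$ are defined, $H$ is constant, and $N$ is split. Let $L/K_0$ be finite.

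The generic fibre of $g$ is birational to the product of an affine space with a torsor under $G/N$. The Brauer group of a torsor under a simply connected semisimple group is that of the ground field \cite[Sec.\ 9.2]{CTS}. So for each $\beta\in\Br Y_L$ there is a unique $\gamma\in\Br L(U)$ with $g^*\gamma=f^*\beta$. At finite places we have $H^1(L_v,G)=1$ by Kneser's theorem \cite[Thm.\ 6.4]{PR}, so $g$ is surjective on $L_v$-points. Harari's criterion then shows that $\gamma\in\Br X_L$.

Over $\oK$ both $f^*$ and $g^*$ are injective. Hence $\beta\mapsto\gamma$ embeds $\Br Y_L/\Br_1Y_L$ in $\Br X_L/\Br_1X_L$. Extend a given character of the first group to the second. By the previous proof, the extension is realized by an adelic point of $U$ that equals $e$ outside finitely many finite places. Lift this point to $W$ and apply $f$.
\end{proof}

\section{Optimality of the bound}\label{Sec:Sharp}

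In this section $F$ is the free pro-$p$ group on $g_1,\dots,g_d$, with $d\geq2$. Put $Q=p$ if $p$ is odd and $Q=4$ if $p=2$, and let $A=F/F^{pQ}F'=(\Z/pQ\Z)^d$. We construct a quotient $H$ of $F$ with a central extension $E$. A homomorphism $\Gamma_v\to H$ with small image in $A$ will lift to $E$. One with large image will produce a $d$-dimensional isotropic subspace of $H^1(K_v,\F_p)$.

\subsection{Construction of the group}

Divide $\{1,\dots,d\}$ into blocks of size two, together with one block of size three if $d$ is odd. Let $i\mapsto i^+$ permute each block cyclically. Let $\nu$ be a function taking the values $2,3$ on each block of size two, and the values $1,2,3$ on the block of size three. Put
\[
z_i=[g_{i^+},\underbrace{g_i,\dots,g_i}_{Q+\nu(i)}],\qquad z=\omega^pz_1\cdots z_d\in F',
\]
where $\omega$ is the product of the commutators $[g_i,g_j]$ over the blocks $\{i<j\}$ of size two.

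\begin{lemma}\label{Lem:quotients}
\begin{itemize}
\item[(i)] For every surjection $\lambda:F\to\Z/pQ\Z$, there is a homomorphism $\rho_\lambda$ from $F$ to a finite $p$-group such that $\rho_\lambda(z)$ is central of order $p$ and $\rho_\lambda(\Ker\lambda)$ is elementary abelian.
\item[(ii)] Let $p=2$ and let $d$ be even. For every non-trivial character $\psi:F\to\mu_8$, there are a finite $\psi(F)$-module $\Lambda$ killed by $8$ and a lift $\rho_\psi:F\to\psi(F)\ltimes\Lambda$ of $\psi$ such that $\rho_\psi(z)$ is central of order $2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cO$ be a complete discrete valuation ring with uniformizer $\varpi$ and residue field $\F_p$. Let $\kappa:F\to1+\varpi\cO$ be a character that is non-trivial modulo $\varpi^2$, and put $t_i=\kappa(g_i)-1$. Let $D:F\to\cO^d$ be the crossed homomorphism with $D(xy)=D(x)\kappa(y)+D(y)$ that sends $g_i$ to the basis vector $e_i$. It satisfies $D([x,y])=D(x)(\kappa(y)-1)-D(y)(\kappa(x)-1)$. Hence
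\[
D(z_i)=(t_ie_{i^+}-t_{i^+}e_i)\,t_i^{Q+\nu(i)-1},\qquad D(z)=pD(\omega)+\sum_iD(z_i).
\]
The valuation of a vector is the least valuation of its coordinates. That of $D(z_i)$ is $Q+\nu(i)$ if $\val t_i=1$, and is at least $2Q+1>Q+3$ otherwise. If a coordinate of $D(z)$ has valuation $s$, then $\kappa$ and this coordinate of $D$ define a homomorphism from $F$ to a group of affine maps of $\cO/\varpi^{s+1}$. The image of $z$ is the translation by a generator of $\varpi^s\cO/\varpi^{s+1}\cO$, and is central of order $p$.

For (i), lift $\lambda$ to $\Z_p$, and take $\cO=\F_p[[T]]$ and $\kappa=(1+T)^\lambda$. Then $pD(\omega)=0$. Choose a block containing an $i$ with $\val t_i=1$. Only the $z_i$ of this block contribute to the coordinates indexed by the block, and among them the least valuation is attained exactly once. So we can take $s\leq Q+3<pQ$. Since $(1+T)^{pQ}\equiv1\bmod T^{s+1}$, the group $\Ker\lambda$ maps to translations, which form an elementary abelian group.

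For (ii), take $\cO=\Z_2[\psi(F)]$ and $\kappa=\psi$. Then $2D(\omega)$ has valuation $\val(2)+1\leq5$, whereas each $D(z_i)$ has valuation at least $6$. So we can take $s=\val(2)+1$, and $\Lambda=\cO/\varpi^{s+1}$ is killed by $8$.
\end{proof}

Let $U_3(\F_p)$ be the group of upper unitriangular $3\times3$ matrices. Consider all subgroups $L$ with $F^QF'\subseteq L\subseteq F$, and all homomorphisms $L\to U_3(\F_p)$ that send $F'$ into the centre. There are finitely many, and the intersection $R_0$ of their kernels is an open normal subgroup of $F$.

We claim that $z\in R_0$. Each of these homomorphisms kills $(F')^p[F',L]$. In the $\F_p[F/L]$-module $F'/(F')^p[F',L]$, the element $\omega^p$ is zero. So is $z_i$, since it is a multiple of $(g_i-1)^Q=g_i^Q-1=0$. This proves the claim.

Let $R$ be the intersection of $R_0$, of $F^{pQ}F'$, and of the kernels of all the $\rho_\lambda$ and (when defined) all the $\rho_\psi$. In the finite $p$-group $E=F/R$, the element $z$ is central of order $p$. We put $H=E/\langle z\rangle$. This group surjects onto $A$, so it has exactly $d$ generators.

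\subsection{Proof of Theorem \ref{Thm:sharp}}

Identify $\langle z\rangle$ with $\mu_p$, and let $\beta\in\Br_eU$ be the class of $E$. It is transcendental because $z\in E'$. We show that every $\varphi:\Gamma_v\to H$ lifts to $E$, for every place $v$. Then $\beta\in\Br X$ by Harari's criterion, and $\beta$ vanishes on each $X(K_v)$ by continuity. Let $S$ be the image of $\varphi$ in $A$.

Suppose first that $A/S$ is not killed by $Q$. Then $S$ is killed by some surjection $\lambda:A\to\Z/pQ\Z$. By Lemma \ref{Lem:quotients}(i), the image of $\Ker\lambda$ in $E$ retracts onto $\langle z\rangle$. So $E\to H$ splits over a subgroup containing the image of $\varphi$, and $\varphi$ lifts.

Suppose now that $S\supseteq QA$. Then $\Hom(S,\F_p)$ has dimension $d$. Its pullback is a $d$-dimensional subspace $W\subseteq H^1(K_v,\F_p)$. Let $L\subseteq F$ be the inverse image of $S$; it is a free pro-$p$ group containing $F^QF'$. For $\xi,\eta\in\Hom(S,\F_p)$, the map $(\xi,\eta):L\to\F_p^2$ lifts to $U_3(\F_p)$. The lift sends $F'$ into the centre, so it factors through the image of $L$ in $H$. Composing it with $\varphi$ shows that $\xi\cup\eta=0$ in $H^2(K_v,\F_p)$. Thus $W$ is totally isotropic, and local duality gives
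\[
\dim H^1(K_v,\F_p)\geq2d.
\]
This dimension is at most $2$ if $v\nmid p$, and equals $[K_v:\Q_p]+2$ if $v\mid p$. So $v$ is a place as in (b), and $W=W^\perp$.

Let $\epsilon$ be the quadratic character of $K_v(\sqrt{-1})$. For $\xi\in W$ we have $\xi\cup\epsilon=\xi\cup\xi=0$, so $\epsilon\in W$. Extending the corresponding character of $S$ to $A$, we get a non-trivial $\psi:A\to\mu_8$ with $\psi\circ\varphi=\epsilon$. Since $\sqrt2\in K_v$, the cyclotomic character is congruent to $\epsilon$ modulo $8$.

Take $\Lambda$ as in Lemma \ref{Lem:quotients}(ii), and let $\Lambda_0\subseteq\Lambda$ be generated by $\rho_\psi(z)$. The extension $E\to H$ is the pullback of $\psi(F)\ltimes\Lambda\to\psi(F)\ltimes\Lambda/\Lambda_0$. So $\varphi$ gives a cocycle in the Tate twist $(\Lambda/\Lambda_0)(1)$, and it is enough to lift this cocycle to $\Lambda(1)$. The obstruction lies in the kernel of $H^2(K_v,\Lambda_0(1))\to H^2(K_v,\Lambda(1))$. The local invariant identifies this map with the inclusion $\Lambda_0\subseteq\Lambda$. Hence the obstruction is zero. \qed

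\section{The smallest examples}\label{Sec:Small}

In this section $p$ is odd.

\subsection{A group of order $p^6$}\label{SSec:p6}

Let $B=\F_p[s,t]/(s^2,st,t^3)$, with basis $1,t,t^2,s$, and let $z=t^2-s$. Let $G=\langle x,y\rangle$ be the non-abelian group of order $p^3$ and exponent $p$. Let $x$ and $y$ act on $B$ as multiplication by $1+t$ and $1+s$. They fix $z$. So the $K$-group $E=(B\otimes\mu_p)\rtimes G$ is a central extension by $\mu_p$ of the group
\[
H=\bigl((B/\F_pz)\otimes\mu_p\bigr)\rtimes G,
\]
which has order $p^6$. Let $\beta\in\Br_eU$ be the obstruction to lifting the $H$-torsor $SL_n\to U$ to $E$.

\begin{lemma}\label{Lem:split}
The extension $E\to H$ splits over the inverse image of every maximal subgroup of $G$.
\end{lemma}

\begin{proof}
Such a subgroup acts on $B$ through the powers of some $h=(1+t)^a(1+s)^b$. If $p\nmid a$, the ideal $(h-1)B$ is spanned by $t^2$ and $at+bs$. If $p\mid a$, it is spanned by $s$. In neither case does it contain $z$. So there is an $h$-invariant linear form on $B$ that is non-zero on $z$, and its kernel gives the splitting.
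\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:anyK}]
Over $K'=K(\mu_p)$ the group $H$ is constant and generated by elements of order $p$. So $\Br_aX_{K'}=0$ by Lemma \ref{Lem:alg}(i). At a finite place of $K'$ prime to $p$, every homomorphism from the local Galois group to $G$ has abelian image, by the tame relation. Lemma \ref{Lem:split} and Harari's criterion then give $\beta_{K'}\in\Br X_{K'}$. The group $\Br_eU$ is killed by $|H|$, and $[K':K]$ is prime to $p$. By restriction and corestriction we get $\Br_aX=0$ and $\beta\in\Br X$.

Let $v\mid p$. The maximal pro-$p$ quotient of $\Gamma_v$ surjects onto a free pro-$p$ group of rank $2$. Indeed, it is free of rank $[K_v:\Q_p]+1$ if $\mu_p\not\subset K_v$ \cite[Thm.\ 7.5.11]{NSW}, and otherwise we kill the $a_i$ in \eqref{Eq:Dem}. So we may let $\Gamma_v$ act on $B$ through a surjection $\Gamma_v\to G$. A cocycle in $(B/\F_pz)(1)$ then defines a cocycle in $H$, which lifts to $E$ exactly when the first lifts to $B(1)$.

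If all of them lifted, $H^2(K_v,\mu_p)\to H^2(K_v,B(1))$ would be injective. By local duality, some $G$-invariant linear form on $B$ would be non-zero on $z$. But invariant forms kill the ideal $(s,t)$. So $\beta$ is non-zero at some point of $U(K_v)$. Taking $e$ at the other places proves \eqref{Eq:pure}.

By Lemma \ref{Lem:split}, $\beta$ is split by a cyclic cover of $U$ of degree $p$, with class $\xi\in H^1(U,\Z/p\Z)$. So $\beta$ is a cyclic algebra: on a dense open $U_0$ we have $\beta=\xi\cup\eta$, with $\eta\in H^1(U_0,\mu_p)$. Let $\lambda$ be the torsor with class $(\xi,\eta)$. It is geometrically connected, since otherwise $\xi$ and $\eta$ would be linearly dependent over $\oK$ and $\beta$ would be algebraic. If an adelic point $P$ lifts to the twist by $(a,b)\in H^1(K,\Z/p\Z\times\mu_p)$, then $(P,\beta)_{BM}=\sum_v\inv_v(a\cup b)=0$. Hence $X(\A_K)^\lambda\subseteq X(\A_K)^\beta\neq X(\A_K)$.
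\end{proof}

\subsection{Groups of order $p^5$}

We use the following facts, due to Moravec \cite{Mor} and to Hoshi, Kang and Kunyavskii; see \cite[Thms.\ 1.6, 1.12 and 2.3]{HKK}, which also gives the earlier references. Groups of order dividing $p^4$ have $B_0=0$. There are groups $H=\langle f_1,\dots,f_5\rangle$ of order $p^5$ with $B_0(H)\neq0$, in which $f_5$ is central and
\[
[f_2,f_1]=f_3,\quad[f_3,f_1]=f_4,\quad[f_4,f_1]=[f_3,f_2]=f_5,\quad[f_4,f_2]=[f_4,f_3]=1.
\]
For $p\geq5$ one of them has $f_i^p=1$ for all $i$. For $p=3$, the groups of order $3^5$ with $B_0\neq0$ are exactly the three with these relations and
\[
f_1^3\in\langle f_5\rangle,\qquad f_2^3=f_4^{-1},\qquad f_3^3=f_5^{-1},\qquad f_4^3=f_5^3=1.
\]
All these groups are metabelian of class $4$, and are generated by $f_1$ and $f_2$.

\begin{proof}[Proof of Theorem \ref{Thm:orders}]
Property \eqref{Eq:pure} requires $B_0(H)\neq0$, and hence $|H|\geq p^5$. Let $H$ be one of the groups just listed. Every $p$-adic completion of $K$ is $2$-large. By Theorem \ref{Thm:main}, $H$ therefore satisfies \eqref{Eq:pure} if and only if $\Br_aX=0$ and $\Br X\neq\Br_1X$. Let $E$ be a central extension of $H$ by $\mu_p$ whose class in $B_0(H)$ has order $p$. Choose lifts $y_1,y_2\in E$ of $f_1,f_2$; they generate $E$. Central elements of $H$ have central lifts, so $E$ has class $4$.

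\emph{The case $p\geq5$.} After changing $E$ by an element of $\Ext(H^{ab},\mu_p)$, we may assume that $y_1^p=y_2^p=1$. A $p$-group of class less than $p$ that is generated by elements of order $p$ has exponent $p$ \cite[Sec.\ III.10]{Hup}. So $E$ and $H$ have exponent $p$. Lemmas \ref{Lem:alg}(i) and \ref{Lem:unram} now give $\Br_aX=0$ and a transcendental class.

\emph{The case $p=3$.} Put $y_3=[y_2,y_1]$, $y_4=[y_3,y_1]$ and $y_5=[y_4,y_1]$. These elements commute with each other, $y_4$ commutes with $y_2$, and $y_5$ and $y_1^3$ are central. Expanding the trivial commutators $[y_4,y_1^3]$, $[y_3,y_1^3]$ and $[y_2,y_1^3]$ gives
\begin{equation}\label{Eq:cubes}
y_5^3=1,\qquad y_4^3y_5^3=1,\qquad y_3^3y_4^3y_5=1.
\end{equation}
So $\langle y_4,y_5,\mu_3\rangle$ has exponent $3$. The quotient of $E$ by this subgroup has exponent $3$ as well, and thus $\exp E$ divides $9$. If $\mu_9\subset K$ we conclude as before.

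Assume that $\mu_9\not\subset K$. We show that $\Br X=\Br_1X$; Proposition \ref{Prop:anyK} then shows that the minimum is $3^6$. Suppose that $\beta=\beta_0+\alpha\in\Br_eX$ is transcendental, and take for $E$ the extension with class $\beta_0\in H^2(H,\mu_3)$. By Chebotarev's theorem there is a place $v$ with $Nv\equiv7\bmod9$, at which $\alpha$ is unramified and $\beta$ vanishes on $X(K_v)$. Since $f_2^{-1}f_3f_2=f_3f_5=f_3^7$, there is a tame homomorphism $\varphi:\Gamma_v\to H$ with $\varphi(\tau)=f_3$ and $\varphi(\sigma)=f_2^{-1}$.

The map $\varphi^{ab}$ is unramified, so $\alpha(\varphi)=0$. Hence $\beta_0(\varphi)=0$, and $\varphi$ lifts to $E$. The tame relation for the lift gives $[y_3,y_2]=y_3^6$. The subgroup $\langle y_3,y_4,y_5\rangle$ is therefore normal, and so equals $E'$. By \eqref{Eq:cubes} it has order at most $27=|H'|$. Thus $E'\cap\mu_3=1$, contrary to $\bar\beta\neq0$.
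\end{proof}

\begin{example}
Demeio's theorem also holds as stated, with exponent $p$, for $p=3$. For any odd $p$ with $\mu_p\subset K$, let $E$ be the largest group of class $2$ and exponent $p$ on generators $g_1,\dots,g_4$ with $[g_1,g_3]=[g_1,g_4]=1$. Let $z=[g_1,g_2][g_3,g_4]$. Then $H=E/\langle z\rangle$ has order $p^7$. An element of $\Lambda^2\F_p^4$ mapping to $z^c\in E'$ has Pfaffian $c^2$, so no non-trivial power of $z$ is a commutator. By Lemmas \ref{Lem:alg} and \ref{Lem:unram}, $\Br_aX=0$ and $E$ defines an unramified class. At $v\mid p$, send $a_1,b_1,a_2,b_2$ in \eqref{Eq:Dem} to $g_1,\dots,g_4$, and the other generators to $1$. Then $r$ takes the value $z$, so \eqref{Eq:pure} holds.
\end{example}

\begin{remark}
For the groups of order $p^5$ above, no non-zero element of $B_0(H)$ is inflated from $H^{ab}$, since $\Lambda^2H^{ab}\to H'/[H',H]$ is an isomorphism. So in \cite[Prop.\ 1.4]{Dem} the word ``metabelian'' should be read as ``of class two'', which is the case applied there. We do not use that proposition.
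\end{remark}

\appendix

\section{An elementary fact on commutators}\label{App:word}

The case $m=0$ of the following lemma is classical. The proof is a successive approximation, in the style of \cite{Lab}.

\begin{lemma}\label{Lem:word}
Let $E$ be a finite $p$-group generated by $g_1,\dots,g_d$. Let $m$ be an integer divisible by $p$, and by $4$ if $p=2$. Then every element of $E'$ is of the form
\[
w(u)=u_1^m[u_1,g_1][u_2,g_2]\cdots[u_d,g_d],\qquad u_1\in E',\quad u_2,\dots,u_d\in E.
\]
\end{lemma}

\begin{proof}
Put $D_1=E'$ and $D_{j+1}=D_j^p[D_j,E]$. The quotient $V_j=D_j/D_{j+1}$ is an $\F_p$-vector space, central in $E/D_{j+1}$. Let $C_j=\{t\in E:[t,E]\subseteq D_j\}$. Then $C_1=E$, and $C_j\supseteq D_{j-1}$ for $j\geq2$. For $t\in C_j$, the map $x\mapsto[t,x]$ is a homomorphism $E\to V_j$. Hence
\begin{equation}\label{Eq:A1}
[C_j,E']\subseteq D_{j+1}.
\end{equation}
For $t\in C_j$ and $c=[t,x]$ we have $[t^p,x]=c^{t^{p-1}}\cdots c^tc$ and $c^{t^i}\equiv c[c,t]^i\bmod D_{j+2}$. So $t^p\in C_{j+1}$ and
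\begin{equation}\label{Eq:A2}
[t^p,x]\equiv[t,x]^p\,[t,x,t]^{\binom p2}\mod D_{j+2}.
\end{equation}

We use two ways of changing $u$. By \eqref{Eq:A1}, their effect on $w(u)$ modulo $D_{j+1}$ is as follows:
\begin{itemize}
\item replacing $u_i$ by $u_it$, with $i\geq2$ and $t\in C_j$, multiplies it by $[t,g_i]$;
\item replacing $u_1$ by $u_1t$, with $j\geq2$ and $t\in D_{j-1}$, multiplies it by $t^m[t,g_1]$.
\end{itemize}
Let $W_j\subseteq V_j$ be the span of all these factors. It is enough to prove that $W_j=V_j$ for all $j$. Indeed, given $z\in E'$, a solution of $w(u)\equiv z\bmod D_j$ can then be corrected to a solution modulo $D_{j+1}$, starting from $u=1$. For $j=1$ the equality holds because $V_1$ is spanned by the $[g_a,g_b]$ with $a<b$.

Let $j\geq2$. By \eqref{Eq:A1}, the maps $t\mapsto t^p$ and $t\mapsto[t,g_i]$ induce linear maps $\pi,T_i:V_{j-1}\to V_j$. Their images span $V_j$. Moreover $\pi T_i=T_i\pi$, because the last factor of \eqref{Eq:A2} lies in $D_{j+2}$ when $t\in E'$. For $x\in V_{j-1}$ we have
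\[
T_1x\equiv-\tfrac mp\,\pi x,\qquad T_ix\equiv0\quad(i\geq2)\pmod{W_j}.
\]
In a monomial in $\pi$ and the $T_i$, we may move the leftmost $T_i$ to the front and replace it by a multiple of $\pi$. Repeating this gives $V_j=W_j+\pi^{j-1}V_1$.

It remains to show that $\pi^{j-1}[g_a,g_b]\in W_j$ for $a<b$. The element $t=g_a^{p^{j-1}}$ lies in $C_j$, and $b\geq2$, so $[t,g_b]\in W_j$. If $p$ is odd, \eqref{Eq:A2} and induction give $[t,g_b]=\pi^{j-1}[g_a,g_b]$ in $V_j$. If $p=2$, they give the same equality modulo $\sum_iT_iV_{j-1}$. This sum lies in $W_j$, because $m/2$ is even.
\end{proof}

\section{Other works where related ideas appear}\label{App:other}

Elements of $H_2(H)$ are represented by $H$-covers of closed surfaces, and $B_0(H)$ is dual to the quotient of $H_2(H)$ by the classes of tori. Samperton \cite{Sam} uses this to study group actions on surfaces. Theorem \ref{Thm:local} is an arithmetic counterpart, with the Demushkin group in place of the surface group.

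The semidirect product of Section \ref{SSec:p6} follows the pattern of \cite[Sec.\ 5]{DLN}: a class that vanishes on all the subgroups that occur tamely, but not on a wild decomposition group. Linh \cite{Linh} constructs transcendental obstructions to the Hasse principle on homogeneous spaces. He controls local invariants through the bound on $\dim H^1(K_v,\F_p)$, for groups of class two with at least $2[K:\Q]+6$ generators. Section \ref{Sec:Sharp} relies on the same bound, with a different construction that reaches the exact number of generators. A reduction to finite stabilizers like the one in the proof of Corollary \ref{Cor:hom} appears in work of Linh and Wang \cite[Sec.\ 2.2]{LW}.

Bright and Newton \cite{BN}, and Ambrosi, Newton and Pagano \cite{ANP}, obtain transcendental obstructions to weak approximation over finite extensions from global $2$-forms, at places of good reduction. The varieties of Corollary \ref{Cor:hom} are geometrically unirational, and so have no non-zero global $2$-forms.

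\end{document}
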